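\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\mathbb}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Hypersurfaces that are not fibred in rational curves,\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a very general hypersurface of degree $d\geq 5$ and of any dimension $n\geq 3$, over an uncountable algebraically closed field, has no rational fibration in geometrically rational curves. In characteristic three we need $d\geq 6$. Such a hypersurface is therefore neither ruled nor birational to a conic bundle, and in positive characteristic this remains true after any purely inseparable modification. Outside characteristic three, the same holds for very general quartic sections of varieties of positive sectional genus. The proof uses the secant variety of an elliptic quintic to degenerate to a fibration over an elliptic curve, and then descends a tower of cyclic covers along their fixed divisors.
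\end{abstract}

\section{Introduction}

We say that a variety $X$ of dimension $n$ is \emph{fibred in rational curves} if there is a dominant rational map $X\dashrightarrow Y$, with $\dim Y=n-1$, such that the reduced components of the geometric generic fibre are rational curves. Ruled varieties and conic bundles have this property. In positive characteristic so do wild conic bundles, quasi-elliptic fibrations, and all their purely inseparable covers and quotients.

A smooth cubic hypersurface becomes a conic bundle after projection from a line. In higher degree, a Fano hypersurface $X_d\subset\bb P^{n+1}$ is still covered by rational curves, and the problem is whether some of them form a fibration. For $n\geq3$, Koll\'ar \cite{Kol95} proved that a very general complex $X_d$ is not ruled if $d\geq 2\lceil (n+3)/3\rceil$, and not birational to a conic bundle if $d\geq 3\lceil (n+3)/4\rceil$. Building on work of Chen--Stapleton \cite{CS} and Chen--Church--Ji--Stapleton \cite{CCJS}, Fiammengo \cite{Fia} recently lowered these two bounds to
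\begin{equation}\label{eq:known}
d\geq 2\left\lceil\frac{n+2}{3}\right\rceil
\qquad\text{and}\qquad
d\geq 3\left\lceil\frac{n+2}{4}\right\rceil ,
\end{equation}
and asked whether a very general hypersurface with $d\geq4$ can be birational to a conic bundle.

These results rest on differential forms on an inseparable cover in characteristic two or three. The degree has to grow linearly with the dimension, and the obstruction does not survive inseparable maps. For stable irrationality much better bounds are available. After the logarithmic bound of Schreieder \cite{Sch}, Hotchkiss \cite{Hot} treated all $d\geq5$ and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} treated $d=4$, in every dimension and in characteristic different from two. Their special fibres are quadric bundles, and so are themselves fibred in rational curves.

Our main result replaces (\ref{eq:known}) by a constant. It holds in every characteristic and is insensitive to purely inseparable maps. In both theorems below, $k$ is an uncountable algebraically closed field.

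\begin{theorem}\label{thm:main}
Let $X_d\subset\bb P^{n+1}_k$ be a very general hypersurface of dimension $n\geq3$ and degree $d\geq5$. If $\chr k=3$, assume $d\geq6$. Then $X_d$ is not fibred in rational curves.

In particular, there is no birational or purely inseparable dominant rational map, in either direction, between $X_d$ and a ruled variety or a conic bundle.
\end{theorem}

Thus a very general Fano hypersurface in this range is never purely inseparably uniruled, however large its dimension. Over $\bb C$, the theorem answers the question of \cite{Fia} negatively for $d\geq5$. Our method does not reach quartic hypersurfaces (see Remark \ref{rem:quartic}), and it says nothing about the ruledness of cubics. It does reach degree four in most other ambient varieties.

\begin{theorem}\label{thm:main2}
Assume $\chr k\neq3$. Let $W\subset\bb P^N_k$ be a smooth projective variety of dimension at least three whose general curve section has positive genus. Then a very general section of $W$ by a hypersurface of degree $d\geq4$ is not fibred in rational curves.
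\end{theorem}

For example, $W$ can be any smooth complete intersection of dimension at least three other than a linear space or a quadric. The bound in Theorem \ref{thm:main2} is optimal. Indeed, let $W=E\times\bb P^n$ be Segre embedded, with $E$ an elliptic curve and $n\geq7$. The generic fibre of a general cubic section over $E$ contains a line by the Tsen--Lang theorem, so this section is fibred in conics.

The proofs start from the fact that a tame automorphism of order at least three of a conic has two \emph{rational} fixed points, because their multipliers differ. Hence, on a variety with an equivariant fibration in rational curves, a fixed divisor is either fibred in rational curves itself or has a birational twin. In Section \ref{sec:obstruction} we apply this repeatedly to chains $x_3x_4^3+x_4x_5^3+\cdots$, in which each link raises the dimension but not the degree. The group action is supplied by monodromy over a curve of positive genus, which no rational curve can dominate. In Section \ref{sec:proofs} we find such a fibration in a degeneration of quintics.

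Fixed divisors that cannot be produced by blowing up are a classical tool for Cremona groups (see \cite{Bla}). They are the incompressible divisors of Kresch--Tschinkel \cite{KT}, and following them along a chain of subgroups was suggested by the co-multiplication of Kontsevich--Pestun--Tschinkel \cite{KPT}. The idea of keeping the degree small by making the hypersurface singular along a non-linear subvariety, and then passing to the normal cone, is taken from \cite{BBPZ}.

\section{An obstruction to fibrations in rational curves}\label{sec:obstruction}

In this section $k$ is any algebraically closed field, and a function field is a finitely generated extension of $k$. The letter $G$ denotes a finite cyclic group of order invertible in $k$. It acts by $k$-automorphisms, not necessarily faithfully. A discrete valuation $v:L^\times\twoheadrightarrow\bb Z$ of a function field is \emph{divisorial} if it is trivial on $k$ and its residue field $\kappa(v)$ has transcendence degree $\trdeg_kL-1$. In that case $\kappa(v)$ is again a function field.

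\begin{definition}\label{def:fibred}
A function field $L$ is \emph{fibred over} a subfield $k\subset K\subset L$ if $\trdeg_KL=1$ and there is a $K$-embedding $L\hookrightarrow\overline K(x)$. We call $L$ \emph{fibred} if such a $K$ exists. If $G$ acts on $L$, we call $L$ \emph{$G$-fibred} if $K$ can be chosen $G$-stable.
\end{definition}

By L\"uroth's theorem, a variety is fibred in rational curves exactly when its function field is fibred. We use the same words for varieties and for their function fields. Note that $G$ is allowed to act nontrivially on the base and along the fibres. Our criterion is the following.

\begin{proposition}\label{prop:criterion}
Let $E$ be a smooth projective curve of positive genus, let $R=\cO_{E,s}$ for a closed point $s$, and let $t\in R$ be a uniformizer. Let $\Phi\in R[x_1,\dots,x_n]$ be one of the polynomials
\begin{align*}
\textup{(i)}\quad &P(x_1,x_2,x_3)+\sum_{i=3}^{n-1}x_ix_{i+1}^3, && n\geq3,\ \chr k\neq3,\\
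\textup{(ii)}\quad &x_1^3+x_2^3+\sum_{i=2}^{n-1}x_ix_{i+1}^3, && n\geq2,\ \chr k\neq3,\\
\textup{(iii)}\quad &x_1^2+x_2^4+\sum_{i=2}^{n-1}x_ix_{i+1}^4, && n\geq2,\ \chr k\neq2,
\end{align*}
where $P$ is a cubic form over $R$ whose reduction modulo $t$ defines a smooth plane curve. Then $Y=\{\Phi+t=0\}\subset\bb A^n_{k(E)}$ is integral, and its function field, regarded as a function field over $k$, is not fibred.
\end{proposition}

We need three general lemmas.

\begin{lemma}\label{lem:inseparable}
Let $L\subset L'$ be a $G$-equivariant finite purely inseparable extension of function fields. Then $L$ is $G$-fibred if and only if $L'$ is.
\end{lemma}

\begin{proof}
We may assume $\chr k=p>0$. Choose a power $q$ of $p$ with $L'^q\subset L$. An embedding $L\hookrightarrow\overline K(x)$ extends to $L'\hookrightarrow\overline K(x^{1/q})$, so $L'$ is fibred over $K$ whenever $L$ is. Conversely, if $L'$ is fibred over $K'$, then $L$ is fibred over $K'\cap L$, since $K'$ is algebraic over this field. Both constructions preserve $G$-stability.
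\end{proof}

The next lemma is a form of the ruled residue theorem \cite{Ohm}. It plays the role of the specialization results used in \cite{Kol95} and \cite[Prop.~3.6]{CCJS}.

\begin{lemma}\label{lem:vertical}
Let $L$ be fibred over a $G$-stable subfield $K$, and let $v$ be a $G$-invariant divisorial valuation of $L$ that is nontrivial on $K$. Then $\kappa(v)$ is $G$-fibred.
\end{lemma}

\begin{proof}
The residue field $\kappa_0$ of $v|_K$ is a $G$-stable subfield of $\kappa(v)$. We have $\trdeg_k\kappa_0\leq\trdeg_kK-1$ and $\trdeg_{\kappa_0}\kappa(v)\leq1$. Both are equalities because $v$ is divisorial.

Extend $v$ to a $\bb Q$-valued valuation of the algebraic extension $\overline K(x)$ of $L$. On $\overline K$ it has value group $\bb Q$ and residue field $\overline{\kappa}_0$. Take a unit $f\in L$ whose residue is transcendental over $\kappa_0$, and factor it as
\[
f=c\prod_i\left(\frac{x-a_i}{b_i}\right)^{n_i},\qquad a_i,b_i,c\in\overline K,\quad n_i\in\bb Z,
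\]
with $b_i$ chosen so that each $(x-a_i)/b_i$ is a unit. Then $c$ is a unit too, so some $y=(x-a_i)/b_i$ has transcendental residue $\overline y$. This forces $v(\sum c_jy^j)=\min_j v(c_j)$ for $c_j\in\overline K$. Hence $\overline K(x)=\overline K(y)$ has residue field $\overline\kappa_0(\overline y)$, and $\kappa(v)$ is fibred over $\kappa_0$.
\end{proof}

We also use an equivariant version of Abhyankar's theorem \cite{Abh} that exceptional divisors are ruled.

\begin{lemma}\label{lem:exceptional}
Let $G$ act on a smooth variety $Z$, and let $v$ be a $G$-invariant divisorial valuation of $k(Z)$ whose centre on $Z$ has codimension at least two. Then $\kappa(v)$ is $G$-fibred.
\end{lemma}

\begin{proof}
Shrink $Z$ to a $G$-stable open set on which the centre is nonempty and smooth, blow up the centre, and repeat. By the lemma of Zariski and Abhyankar \cite[Lem.~2.22]{Kol13}, the centre of a divisorial valuation becomes a divisor after finitely many such steps. So $\kappa(v)$ is the function field of the projectivized normal bundle of a $G$-stable subvariety $T$, of codimension $c\geq2$, in a smooth $G$-variety.

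The conormal space at the generic point of $T$ is a $k$-linear representation of $G$, so it is spanned by eigenvectors. We can therefore choose a $k(T)$-basis $e_1,\dots,e_c$ of eigenvectors. Then $\kappa(v)=k(T)(e_2/e_1,\dots,e_c/e_1)$ is fibred over the $G$-stable subfield obtained by omitting $e_c/e_1$.
\end{proof}

Let $G$ act on $L$ and let $g\in G$. We call a divisorial valuation $v$ of $L$ \emph{$g$-fixed} if it is invariant under all of $G$ and $g$ acts trivially on $\kappa(v)$. The following lemma is the main step.

\begin{lemma}\label{lem:twin}
Suppose that $g\in G$ acts on $L$ as an automorphism of order $m\geq3$. Suppose that there is exactly one $g$-fixed valuation $v$ for which $\kappa(v)$ is not $G$-fibred. Then $L$ is not $G$-fibred.
\end{lemma}

\begin{proof}
Assume that $L$ is fibred over a $G$-stable subfield $K$. Enlarging $K$, we may assume that it is algebraically closed in $L$. By Lemma \ref{lem:vertical}, $v$ is trivial on $K$. So $K$ embeds equivariantly in $\kappa(v)$, and $g$ acts trivially on $K$.

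Let $K'$ be the perfect closure of $K$, and put $L'=LK'$ inside the perfect closure of $L$. The action of $G$ extends uniquely to both fields. The perfect field $K'$ is algebraically closed in $L'$, so $L'$ is the function field of a smooth projective geometrically integral curve $C$ over $K'$. The embedding $L\hookrightarrow\overline K(x)$ extends to $L'$, so $C_{\overline K}\cong\bb P^1_{\overline K}$. Since $L'/L$ is purely inseparable, the closed points of $C$ correspond bijectively to the discrete valuations of $L$ that are trivial on $K$. The residue fields change only by purely inseparable extensions.

The element $g$ is a $K'$-automorphism of $C$ of order $m$, and $m$ is invertible in $k$. It therefore has exactly two geometric fixed points $c_+$ and $c_-$. It acts on their cotangent lines by $\zeta$ and $\zeta^{-1}$, where $\zeta\in k$ is a primitive $m$-th root of unity. As $m\geq3$, these scalars are different. The Galois group of $\overline K/K'$ commutes with $g$ and fixes $\zeta$, so both points are $K'$-rational. The group $G$ also commutes with $g$ and fixes $\zeta$, so both points are $G$-invariant.

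We obtain two distinct $G$-invariant divisorial valuations $v_+$ and $v_-$ of $L$ with
\[
K\subset\kappa(v_\pm)\subset K'.
\]
Both are $g$-fixed. Since $g$ acts trivially on $\kappa(v)$, the geometric points of $C$ lying over $v$ are fixed by $g$, so $v$ is one of $v_\pm$. By Lemma \ref{lem:inseparable}, $K$ is not $G$-fibred, and hence neither $\kappa(v_+)$ nor $\kappa(v_-)$ is. This contradicts the uniqueness of $v$.
\end{proof}

Now let $\Psi\in k[x_1,\dots,x_r]$, with $r\geq2$, be weighted homogeneous of degree one for positive rational weights $a_1,\dots,a_r$. Suppose that the weights have a common denominator $M$ invertible in $k$. Then $G=\mu_M$ acts on
\[
V_\Psi:=\{\Psi+1=0\}\subset\bb A^r_k,\qquad \zeta\cdot x_i=\zeta^{Ma_i}x_i .
\]
We call $\Psi$ \emph{obstructed} if $\Psi+1$ is irreducible and $V_\Psi$ is not $G$-fibred. This does not depend on the choice of $M$.

\begin{lemma}\label{lem:link}
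Let $m\geq3$ be invertible in $k$ and let $j\geq1$. Suppose that $\Psi$ is obstructed, that all its weights lie in $m^{-j}\bb Z$, and that $a_r=b/m^j<1$ with $b$ prime to $m$. Give a new variable $x_{r+1}$ the weight $(m^j-b)/m^{j+1}$. Then
\[
\Psi'=\Psi+x_rx_{r+1}^m
\]
is obstructed. In particular, $\Psi'$ satisfies the same hypotheses with $j+1$ in place of $j$.
\end{lemma}

\begin{proof}
The polynomial $\Psi'+1$ is primitive in $x_{r+1}$, and it is irreducible by Eisenstein's criterion at $\Psi+1$. Its function field is the Kummer extension
\[
L=k(\bb P^r)(x_{r+1}),\qquad x_{r+1}^m=-\frac{\Psi+1}{x_r}.
\]
Let $G=\mu_{m^{j+1}}$ and let $g\in G$ have order $m$. Then $g$ fixes $x_1,\dots,x_r$ and multiplies $x_{r+1}$ by a primitive $m$-th root of unity. So $g$ generates the Galois group of $L/k(\bb P^r)$.

The extension is tame. Hence the $g$-fixed valuations of $L$ correspond bijectively to the $G$-invariant divisorial valuations of $k(\bb P^r)$ that are totally ramified in $L$, and corresponding valuations have the same residue field. At such a valuation the function $(\Psi+1)/x_r$ is not a unit. So its centre on $\bb P^r$ is one of the following.
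\begin{enumerate}
\item The closure of $V_\Psi$. This valuation is totally ramified, and its residue field is not $G$-fibred by assumption.
\item The hyperplane $x_r=0$ or the hyperplane at infinity. Each is a projective space of dimension $r-1\geq1$ with a diagonal action, so it is $G$-fibred.
\item A subvariety of codimension at least two. The residue field is then $G$-fibred by Lemma \ref{lem:exceptional}.
\end{enumerate}
Lemma \ref{lem:twin} now shows that $L$ is not $G$-fibred.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
We first show that the reduction $\overline\Phi\in k[x_1,\dots,x_n]$ is obstructed. The polynomials $x_1^3+x_2^3$ and $x_1^2+x_2^4$, with weights $(\frac13,\frac13)$ and $(\frac12,\frac14)$, are obstructed because they give curves of genus one.

For $\overline P$, with weights $(\frac13,\frac13,\frac13)$, the closure of $V_{\overline P}$ is the smooth cubic surface $\{\overline P+x_0^3=0\}$. The fixed locus of a generator $g$ of $\mu_3$ on this surface is the genus one curve $x_0=0$, which is not fibred. Every other $g$-fixed valuation is centred at a point, so its residue field is $\mu_3$-fibred by Lemma \ref{lem:exceptional}. Thus $\overline P$ is obstructed by Lemma \ref{lem:twin}.

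Applying Lemma \ref{lem:link} repeatedly, with $m=3$ in cases (i) and (ii) and $m=4$ in case (iii), shows that $\overline\Phi$ is obstructed. The polynomial $\Phi$ is weighted homogeneous of degree one for the same weights $a_i$. Let $M$ be a power of $m$ that is a common denominator for them, and put $G=\mu_M$.

Next we untwist $Y$. The ring $R'=R[\tau]/(\tau^M-t)$ is a discrete valuation ring with uniformizer $\tau$ and residue field $k$. The substitution $x_i=\tau^{Ma_i}x_i'$ gives
\[
\Phi(x)+t=t\,(\Phi(x')+1).
\]
The reduction of $\Phi(x')+1$ modulo $\tau$ is irreducible and has the same weighted degree, so $\Phi(x')+1$ is irreducible in $R'[x']$. Therefore $A=R'[x']/(\Phi(x')+1)$ is a domain and $Y$ is integral. If $L$ is the function field of $Y$, then $\Frac A=L[\tau]/(\tau^M-t)=:L'$.

Let $G$ act on $L'$ over $L$ by $\zeta\cdot\tau=\zeta^{-1}\tau$. Then $\zeta\cdot x_i'=\zeta^{Ma_i}x'_i$. The prime ideal $\tau A$ defines a $G$-invariant divisorial valuation $v$ of $L'$, and $\kappa(v)=k(V_{\overline\Phi})$ equivariantly.

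Suppose that $L$ is fibred over $K$, with embedding $L\hookrightarrow\overline K(x)$. Every morphism $\bb P^1_{\overline K}\to E_{\overline K}$ is constant, so $k(E)$ is mapped into $\overline K$. In particular $\tau$ is algebraic over $K$, and the embedding extends to $L'$. Hence $L'$ is fibred over the $G$-stable subfield $K(\tau)$, on which $v$ is nontrivial. By Lemma \ref{lem:vertical}, $V_{\overline\Phi}$ is $G$-fibred. This is impossible because $\overline\Phi$ is obstructed.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:proofs}

From now on $k$ is uncountable. Both theorems use the deformation to the normal cone of a curve, which we set up first.

Let $W\subset\bb P^N_k$ be a smooth projective variety of dimension $n+1\geq3$, and let $E\subset W$ be a smooth curve of positive genus. Fix a point $s\in E$ and an affine chart $\bb A^N\subset\bb P^N$ containing it. Choose generators $u_1,\dots,u_n$ of the ideal $I\subset\cO_{W,s}$ of $E$. Choose also an affine linear function $t$ that restricts to a uniformizer of $R=\cO_{E,s}$. We identify
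\[
\bigoplus_{j\geq0}I^j/I^{j+1}=R[x_1,\dots,x_n],
\]
where $x_i$ is the class of $u_i$.

\begin{lemma}\label{lem:degeneration}
Let $F_1,\dots,F_e$ be polynomials of degree at most $d$ on $\bb A^N$, possibly zero, with $F_j|_W\in I^j$. Let $\Phi_j$ be the class of $F_j|_W$ in $I^j/I^{j+1}$. Suppose that $\Phi=\Phi_1+\dots+\Phi_e$ is one of the polynomials of Proposition \ref{prop:criterion}. Then a very general section of $W$ by a hypersurface of degree $d$ is not fibred in rational curves.
\end{lemma}

\begin{proof}
Let $k_0\subset k$ be a countable subfield over which $W$, $t$ and the $F_j$ are defined. We prove the claim for every equation of degree $d$ whose coefficients are algebraically independent over $k_0$. Let $F'$ be such an equation, written in the affine chart. For an indeterminate $\eps$, put
\begin{equation}\label{eq:family}
F_\eps=\sum_{j=1}^e\eps^{e-j}F_j+\eps^et+\eps^{e+1}F',
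\end{equation}
and let $X\subset W_{k(\eps)}$ be the section that it defines. The coefficients of $F_\eps$ are again algebraically independent over $k_0$. So $X$ is geometrically integral by Bertini's theorem. Moreover, $\Omega=\overline{k(\eps)}$ and $k$ have the same uncountable transcendence degree over $k_0$. There is thus a $k_0$-isomorphism $\Omega\cong k$ carrying $F_\eps$ to $F'$. It suffices to show that $X_\Omega$ is not fibred in rational curves.

We construct a divisorial valuation on the function field of $X$. Let
\[
B=\cO_{W,s}[\eps,u_1/\eps,\dots,u_n/\eps],\qquad\text{so that}\qquad B/\eps B=R[x_1,\dots,x_n].
\]
The element $h=F_\eps/\eps^e$ lies in $B$ and reduces to $\Phi+t$. This polynomial is primitive, and it is irreducible over $k(E)$ by Proposition \ref{prop:criterion}. So $\mathfrak p=(\eps,h)$ is a prime ideal generated by a regular sequence, and $B_{\mathfrak p}$ is a regular local ring with parameters $\eps$ and $h$. Hence $\cO=B_{\mathfrak p}/(h)$ is a discrete valuation ring with uniformizer $\eps$. Its residue field is the function field $L$ of $Y=\{\Phi+t=0\}$. The prime $hB_{\mathfrak p}$ contains no nonzero polynomial in $\eps$, so it is a codimension one point of $W_{k(\eps)}$ lying on $X$. Thus $\Frac\cO$ is the function field of $X$.

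Suppose that $X_\Omega$ is fibred in rational curves. The fibration is defined over a finite extension $k_1$ of $k(\eps)$. Then $k_1(X)$, regarded as a function field over $k$, is fibred over a subfield containing $k_1$. Let $R_1$ be a valuation ring of $k_1$ dominating $R_0=k[\eps]_{(\eps)}$, with uniformizer $\pi$. Its residue field is $k$, so
\[
(\cO\otimes_{R_0}R_1)/(\pi)=L.
\]
Localizing at $(\pi)$ gives a divisorial valuation of $k_1(X)$ that is nontrivial on $k_1$ and has residue field $L$. By Lemma \ref{lem:vertical} for the trivial group, $L$ is fibred. This contradicts Proposition \ref{prop:criterion}.
\end{proof}

To apply case (i) in degree five, we need a quintic that is triple along a curve of positive genus and has a smooth transversal cubic. The secant variety of an elliptic normal quintic is such a hypersurface. This is classical over $\bb C$ (see \cite{Hul}); we give a proof valid in every characteristic.

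\begin{lemma}\label{lem:secant}
Let $E\subset\bb P^4_k$ be an elliptic curve embedded by a complete linear system of degree five. There is a form $S$ of degree at most five, of multiplicity three along $E$, whose cubic term at a general point $s\in E$ defines a smooth curve in the projectivized normal space of $E$ at $s$.
\end{lemma}

\begin{proof}
By Riemann--Roch, any four distinct points of $E$ are linearly independent. So two distinct secant lines can meet only on $E$, and the secant variety $\Sigma$ is an irreducible hypersurface. Let $S$ be its reduced equation.

A general line $\ell$ misses $E$ and meets $\deg S$ distinct secant lines. Since five is prime and $E$ spans $\bb P^4$, projection from $\ell$ maps $E$ birationally onto a plane quintic. The $\delta$-invariants of its singular points add up to $6-1=5$. Each secant meeting $\ell$ gives a pair of points of $E$ with the same image, and a plane curve singularity with $r$ branches has $\delta\geq\binom r2$. Hence $\deg S\leq5$.

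Let $\mu$ be the multiplicity of $S$ along $E$. At a general point $s\in E$, the lowest term of $S$ is a nonzero form $P_s$ of degree $\mu$ on the three-dimensional normal space. Projection from the tangent line at $s$ is given by the complete linear system $|\cO_E(1)(-2s)|$ of degree three. It embeds $E$ as a smooth cubic $E_s$ in the projectivized normal space. Since $S$ vanishes on all secants through $s$, the form $P_s$ vanishes on $E_s$. So $\mu\geq3$.

Suppose that $\mu\geq4$. A ternary form of degree at most five with multiplicity at least four at three non-collinear points is zero. Hence $S$ vanishes on every plane spanned by $s$ and two further points of $E$. Then $P_s$ vanishes on every secant line of $E_s$, so $P_s=0$, a contradiction. Therefore $\mu=3$, and $P_s$ is an equation of $E_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Lemma \ref{lem:degeneration} to $W=\bb P^{n+1}$.

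Assume first that $\chr k\neq3$. Take $E\subset\bb P^4\subset\bb P^{n+1}$ and $S$ as in Lemma \ref{lem:secant}. Since $h^0(\cO_{\bb P^4}(2))=15$ and $h^0(\cO_E(2))=10$, there is a nonzero quadratic form $Q$ on $\bb P^4$ vanishing on $E$. It is not a square because $E$ spans $\bb P^4$. So one of its partial derivatives is a nonzero linear form, and $\{Q=0\}$ is smooth at a general point $s\in E$.

Fix a general $s$. Choose an affine chart $\bb A^4\times\bb A^{n-3}$ around it in which $\bb P^4$ is given by the vanishing of the coordinates $u_4,\dots,u_n$ of the second factor. Regard $S$ and $Q$ as polynomials on the first factor. Complete $u_3=Q$ to generators $u_1,u_2,u_3$ of the ideal of $E$ in $\cO_{\bb A^4,s}$. The powers of this ideal agree with its symbolic powers, so $S\in(u_1,u_2,u_3)^3$. The class of $S$ in $I^3/I^4$ is a cubic form $P\in R[x_1,x_2,x_3]$, and its reduction defines a smooth curve by Lemma \ref{lem:secant}. Put
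\[
F_1=F_2=0,\qquad F_3=S,\qquad F_4=\sum_{i=3}^{n-1}u_iu_{i+1}^3 .
\]
Since $u_3$ is quadratic and $u_4,\dots,u_n$ are linear, these polynomials have degree at most five. They give the polynomial (i) of Proposition \ref{prop:criterion}, so Lemma \ref{lem:degeneration} applies for every $d\geq5$.

If $\chr k=3$, take instead a smooth plane cubic $E\subset\bb P^2\subset\bb P^{n+1}$. In an affine chart $\bb A^2\times\bb A^{n-1}$, let $u_1$ be its cubic equation, and let $u_2,\dots,u_n$ be the coordinates that cut out the plane. Put
\[
F_1=F_3=0,\qquad F_2=u_1^2,\qquad F_4=u_2^4,\qquad F_5=\sum_{i=2}^{n-1}u_iu_{i+1}^4 .
\]
These have degree at most six and give the polynomial (iii). So Lemma \ref{lem:degeneration} applies for every $d\geq6$.

The assertion about purely inseparable maps follows from Lemma \ref{lem:inseparable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Write $\dim W=n+1$, and let $E$ be a general curve section of $W$. In an affine chart, $E$ is cut out transversally by affine linear functions $u_1,\dots,u_n$. The polynomials
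\[
F_1=F_2=0,\qquad F_3=u_1^3+u_2^3,\qquad F_4=\sum_{i=2}^{n-1}u_iu_{i+1}^3
\]
have degree at most four and give the polynomial (ii) of Proposition \ref{prop:criterion}. We conclude by Lemma \ref{lem:degeneration}.
\end{proof}

\begin{remark}\label{rem:quartic}
The chains (i) and (ii) have degree four. In projective space, degree five is needed only to accommodate the curve $E$. There is no quartic substitute for Lemma \ref{lem:secant}: a quartic that is triple along a curve other than a line is singular along the secants of that curve, so its transversal cubic is singular.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abh} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956), 321--348.

\bibitem{Bla} J. Blanc, \emph{Elements and cyclic subgroups of finite order of the Cremona group}, Comment. Math. Helv. 86 (2011), 469--497.

\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702 (2026).

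\bibitem{CCJS} N. Chen, B. Church, L. Ji and D. Stapleton, \emph{The fibering genus of Fano hypersurfaces}, arXiv:2308.12401.

\bibitem{CS} N. Chen and D. Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma 8 (2020), e24.

\bibitem{Fia} E. Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972 (2026).

\bibitem{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509 (2026).

\bibitem{Hul} K. Hulek, \emph{Projective geometry of elliptic curves}, Ast\'erisque 137 (1986).

\bibitem{Kol95} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics 200, Cambridge University Press, 2013.

\bibitem{KPT} M. Kontsevich, V. Pestun and Yu. Tschinkel, \emph{Equivariant birational geometry and modular symbols}, arXiv:1902.09894.

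\bibitem{KT} A. Kresch and Yu. Tschinkel, \emph{Equivariant Burnside groups and representation theory}, arXiv:2108.00518.

\bibitem{Ohm} J. Ohm, \emph{The ruled residue theorem for simple transcendental extensions of valued fields}, Proc. Amer. Math. Soc. 89 (1983), 16--18.

\bibitem{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019), 1171--1199.

\end{thebibliography}

\end{document}
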